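# Linear response for the Lorenz attractor and other sectional-hyperbolic attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that long-time averages of the Lorenz equations are $C^4$ functions of the parameters near their classical values. More generally, the physical measure of a sectional-hyperbolic attractor, in any dimension, is a $C^r$ function of the parameters for every $r<\kappa$, where $\kappa>1$ is an explicit ratio of eigenvalues at the equilibria. The derivatives are limits of ensemble-averaged tangent sensitivities. An example shows that the exponent $\kappa$ is optimal under our hypotheses.

## 1. Introduction

Let $X_s$ be a family of vector fields with a chaotic attractor, and let $\langle J\rangle(s)$ be the long-time average of an observable along typical orbits. Sensitivity analysis of chaos seeks the derivative of $\langle J\rangle$, called the linear response. Wang [W] analysed the least squares shadowing method for uniformly hyperbolic maps, with the expectation that such results extend to systems like the Lorenz equations. For the Lorenz equations, the standard test case of the subject, it has not been known whether the derivative exists.

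### Previous results

Linear response holds for uniformly hyperbolic attractors [R1, R2, BL] and for certain partially hyperbolic systems [Do]. It can fail for tent maps and quadratic maps; see [B]. Wang's theorem assumes that every orbit has the same average. When only almost every orbit does, shadowing captures just one part of the response [N, CW].

For the Lorenz flow there is numerical evidence of linear response [LAH, Re], discussed in Ruelle's review [R3]. The rigorous results give continuity of the physical measure. This was proved by Alves and Soufi [AS] for geometric models, by Bahsoun and Ruziboev [BR] for the classical attractor, and by Araújo [A] for sectional-hyperbolic attracting sets.

Bahsoun and Galatolo [BG] discovered that a cusp can restore linear response. They proved first-order response for tent-like interval maps whose cusp corresponds to $\kappa>4$ below, and noted that only statistical stability is known for the Lorenz flow. The later refinements [O, ORR] also concern interval maps.

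### Results

Let $X_s$ be vector fields on a Riemannian manifold, jointly $C^\infty$ in the point and in a parameter $s$ from a Euclidean space. Write $\phi_s^t$ for the flow. Let $U$ be a relatively compact open set with smooth boundary on which $X_0$ points inward, and put $\Lambda=\bigcap_{t\ge0}\phi_0^t(\overline U)$. We make three assumptions.

**(H1)** $\Lambda$ is *sectional-hyperbolic*. That is, its equilibria are hyperbolic, and there is a continuous invariant splitting $E^s\oplus E^{cu}$ over $\Lambda$, of dimensions $d_s\ge1$ and $d_u+1\ge2$, such that for some $C,c>0$, all $t\ge0$ and all 2-planes $P\subset E^{cu}_x$,
$$\|D\phi_0^t|E^s_x\|\le Ce^{-ct},\qquad \|D\phi_0^t|E^s_x\|\,\|(D\phi_0^{t}|E^{cu}_x)^{-1}\|\le Ce^{-ct},\qquad |\det(D\phi_0^t|P)|\ge C^{-1}e^{ct}.$$

**(H2)** Every equilibrium $o\in\Lambda$ is *Lorenz-like*: $DX_0(o)|E^{cu}$ has a negative eigenvalue $-\gamma$.

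**(H3)** Lebesgue-almost every $X_0$-orbit in $U$ equidistributes to the same measure.

Both (H2) and (H3) hold automatically for a transitive sectional-hyperbolic attractor [APPV, LY, A].

By (H1), the other eigenvalues $\lambda_1,\dots,\lambda_{d_u}$ on $E^{cu}_o$ have real part greater than $\gamma$, and those on $E^s_o$ have real part less than $-\gamma$. Put
$$\kappa_o=\frac{\lambda_1+\dots+\lambda_{d_u}}{\gamma},\qquad \kappa=\min_o\kappa_o>d_u\ge1,$$
with $\kappa=\infty$ if there are no equilibria.

**Theorem A.** *Assume (H1)–(H3). Let $0<r<\kappa$, and let $x_*\in\Lambda$ be a point that is not an equilibrium. There are a closed ball $S$ about $s=0$ and a neighbourhood $V$ of $x_*$ with the following properties.*

*(a) For $s\in S$, Lebesgue-almost every $X_s$-orbit in $U$ equidistributes to a single measure $\mu_s$.*

*(b) For every smooth $J(x,s)$, the function $\langle J\rangle(s)=\int J(\cdot,s)\,d\mu_s$ belongs to $C^r(S)$.*

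*(c) Let $\rho\in C_c^\infty(V)$ and $\chi\in C_c^\infty((0,1))$ have integral one. Put $\chi_T(t)=T^{-1}\chi(t/T)$ and*
$$F_T(s)=\iint \rho(x)\,\chi_T(t)\,J(\phi_s^tx,s)\,dt\,dx .$$
*Then $\|F_T-\langle J\rangle\|_{C^r(S)}=O(T^{-N})$ as $T\to\infty$, for every $N$.*

Since $\kappa>1$, linear response always holds. Part (c) gives the formula
$$\partial_s\langle J\rangle=\lim_{T\to\infty}\iint\rho(x)\chi_T(t)\,\big[DJ(\phi_s^tx,s)\,Y(t,x)+\partial_sJ(\phi_s^tx,s)\big]\,dt\,dx,$$
where $\dot Y=DX_s\,Y+\partial_sX_s$ along the orbit and $Y(0,x)=0$. This justifies a windowed form of the ensemble method of [LAH]. The theorem needs no nonresonance condition, no smoothness of the stable foliation and no mixing of the flow.

At the parameters $(10,28,8/3)$ the Lorenz equations have a transitive sectional-hyperbolic attractor whose only equilibrium is the origin [T, MPP]. There $\gamma=8/3$ and $\lambda_1=(\sqrt{1201}-11)/2$, so $\kappa=4.435\ldots$

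**Corollary B.** *For the Lorenz equations, the physical average of every smooth observable is a $C^4$ function of all three parameters near $(10,28,8/3)$. The same holds for any smooth family of perturbations of the equations.*

**Theorem C.** *For every $\kappa\in(1,\infty)$ there are a one-parameter family of three-dimensional flows satisfying (H1)–(H3) with this $\kappa$, and a smooth $J$, such that $\langle J\rangle$ is not $C^r$ near $0$ for any $r>\kappa$.*

The attracting set in Theorem C is not transitive. We do not decide whether a fifth derivative exists for the Lorenz equations themselves.

### Strategy

We prove that $F_T$ grows at most polynomially in $C^{r'}$ for some $r'>r$, and that it converges faster than any power of $T$ in $C^0$. Interpolation then gives Theorem A.

The first estimate uses shadowing. We continue each orbit segment in $s$ and keep track of the change in its probability. Suppose that a passage near an equilibrium contracts the weak stable coordinate by a factor $\delta$. Then each derivative in $s$ costs a factor $\delta^{-1}$, while such passages have probability about $\delta^\kappa$. This balance gives the threshold $\kappa$.

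The second estimate needs only Hölder regularity. It uses the regularizing effect of the cusp observed in [BG], densities on unstable graphs as in [Do], and norms modelled on those of Demers and Liverani [DL].

### Conventions

If there are no equilibria, replace $\kappa$ by any number larger than $\max(r,2)$. Fix $\eta\in(0,1/4)$ such that, at each equilibrium, all eigenvalues other than $-\gamma$ satisfy $|\operatorname{Re}\lambda|>(1+4\eta)\gamma$. Thus $\kappa>1+4\eta$. Fix $r'\in(r,\kappa)$, an integer $k_0\ge r'$, and $\epsilon\in(0,\eta/2)$ with
$$(k_0+2)\epsilon<\kappa-r'. \tag{1}$$

The ball $S$ will be shrunk finitely many times. Constants $C$ may depend on the order of a derivative, but not on $s$ or on the length of an orbit. We often use the interpolation inequality
$$\|f\|_{C^a}\le C\|f\|_{C^0}^{1-a/b}\|f\|_{C^b}^{a/b},\qquad 0<a<b. \tag{2}$$

## 2. Passage near an equilibrium

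**Lemma 1.** *Near an equilibrium $o$ there are coordinates $(x,y,z)\in\mathbb R^{d_u}\times\mathbb R^{d_s}\times\mathbb R$, smooth in $s$, and arbitrarily small transversal hypersurfaces*
$$\Sigma^{\rm in}=\{|z|=z_0,\ |y|\le c_0z_0,\ |x|\le r_0/2\},\qquad \Sigma^{\rm out}=\{|x|=r_0,\ |y|,|z|\le r_0\}$$
*with the following properties.*

*(i) The local stable and unstable manifolds are $\{x=0\}$ and $W^u_{\rm loc}=\{y=0,z=0\}$. For $s=0$, we have $E^{cu}=\{dy=0\}$ along $W^u_{\rm loc}$, and every orbit in $\Lambda\setminus\{o\}$ converging to $o$ crosses $\{x=0\}\cap\operatorname{int}\Sigma^{\rm in}$.*

*(ii) Orbits starting in $\Sigma^{\rm in}$ with small $x\ne0$ reach $\Sigma^{\rm out}$. For each sign of $z_{\rm in}$, these passages are parametrized by $y_{\rm in}$, $x_{\rm out}$ and $\delta=z_{\rm out}/z_{\rm in}>0$. Let $D^k$ denote derivatives in $(\delta,x_{\rm out},y_{\rm in},s)$. Then*
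$$|D^k(x_{\rm in},y_{\rm out})|\le C\delta^{1+2\eta-k}, \tag{3}$$
*and $j=|\det \partial x_{\rm in}/\partial(\delta,x_{\rm out})|$ satisfies*
$$0<j\le C\delta^{\kappa-1-\epsilon},\qquad |D^kj|\le C\delta^{-k-\epsilon}j. \tag{4}$$

*(iii) Each passage can be parametrized by $\vartheta\in[0,1]$ so that, at fixed $\vartheta$, the derivatives $D^k$ of the position and of $dt/d\vartheta$ are bounded by $C\delta^{-k}(1+|\log\delta|)$, for all $k\ge0$.*

*Proof.* **Coordinates.** Put the equilibrium at the origin, make the linear part block diagonal, and straighten the local stable and unstable manifolds. Here $x$ is unstable, $y$ is strong stable and $z$ is weak stable.

Now $(\dot y,\dot z)$ is a smooth matrix times $(y,z)$. So the substitution $y=z\xi$ gives a smooth vector field in $(x,\xi,z)$, with $\dot z=-\tilde\gamma z$ for a smooth function $\tilde\gamma$ close to $\gamma$. Divide the field by $\tilde\gamma$, so that $z'=-z$ in the new time.

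The origin is a hyperbolic equilibrium of this field. At $s=0$ its eigenvalues are $\lambda_i/\gamma$, $-1$, and $1+\lambda/\gamma$ for the strong stable eigenvalues $\lambda$. Its unstable manifold lies in the invariant plane $z=0$ and is a smooth graph $\xi=b(x,s)$. Replace $y$ by $y-zb(x,s)$. With $w=(\xi,z)$, the system becomes
$$x'=M^+(x,w,s)\,x,\qquad w'=M^-(x,w,s)\,w. \tag{5}$$
In suitable Euclidean norms we have, near the origin,
$$|x|'\ge(1+3\eta)|x|,\qquad |w|'\le-3\eta|w|. \tag{6}$$

The invariance of $\{w=0\}$ says that the bundle $\{dy=0\}$ is invariant along $W^u_{\rm loc}$. It equals $E^{cu}$ at $o$, hence along $W^u_{\rm loc}$ by domination.

Also $X_0\in E^{cu}$ on $\Lambda$, since a nonzero stable component would grow without bound in backward time. By continuity of $E^{cu}$, it follows that $|y|=o(|z|)$ on $\Lambda\cap\{x=0\}$ near the equilibrium. Choosing $r_0$, then $c_0$, then $z_0$ small gives (i).

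**The boundary value problem.** Following Shilnikov (see [De]), prescribe $w(0)=w_0$ and $x(L)=x_1$ in (5), where $L\ge1$ and $|x_1|,|w_0|\le2r_0$. Apply variation of constants, forward for $w$ and backward for $x$. This gives a fixed-point equation on a small ball in $C^0([0,L])$. The map is a contraction and has bounded derivatives of every order, uniformly in $L$.

The same holds after multiplying (5) by a parameter close to $1$, which has the same effect as varying $L$. By the implicit function theorem, $(x,w)(\vartheta L)$ has uniformly bounded derivatives of every order in $(L,x_1,w_0,s)$.

Passages are the solutions with $|x_1|=r_0$ and $w_0=(y_{\rm in}/z_{\rm in},z_{\rm in})$. For them
$$\delta=e^{-L},\qquad \partial_\delta=-\delta^{-1}\partial_L,\qquad dt/d\vartheta=L/\tilde\gamma.$$
This proves (iii). By (6), both $x_{\rm in}$ and $y_{\rm out}=z_{\rm in}e^{-L}\xi(L)$ are $O(e^{-(1+3\eta)L})$. Apply (2) on unit intervals of $L$, with $b$ large. It shows that their derivatives in $(L,x_{\rm out},y_{\rm in},s)$ are $O(e^{-(1+2\eta)L})$, which gives (3).

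**The Jacobian.** Under the linearization of (5), the plane $\{dw=0\}$ stays in the cone $|dw|\le|dx|$. By Liouville's formula, at fixed $w_0$,
$$\frac{d}{dt}\log\det\frac{\partial x(t)}{\partial x(0)}=\kappa_o+O(r_0+|s|).$$
Moving the endpoint along the orbit gives $\partial_Lx(0)=-\partial_{x_1}x(0)\,x'(L)$. Moreover $x'(L)$ is uniformly transverse to the sphere $|x|=r_0$. Therefore, for small $r_0$ and $S$, the quantity $\Delta=|\det\partial x_{\rm in}/\partial(L,x_{\rm out})|$ satisfies
$$C^{-1}e^{-(\kappa_o+\epsilon/3)L}\le\Delta\le Ce^{-(\kappa_o-\epsilon/3)L}.$$
All derivatives of $\Delta$ are bounded. By (2) they are at most $Ce^{-(\kappa_o-2\epsilon/3)L}\le Ce^{\epsilon L}\Delta$. Since $j=\Delta/\delta$, we obtain (4). ∎

We extend $x_{\rm in}$ and $y_{\rm out}$ by zero to $\delta\le0$. By (3), the extension is $C^{1+\eta}$.

## 3. A Markov chain on cross-sections

Return maps have artificial discontinuities at the boundaries of their sections. We remove these by stopping at random.

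**Sections.** Let $O$ be a union of small open balls around the equilibria, such that $x_*\notin O$ and every forward orbit staying in $O$ converges to an equilibrium. Arrange that the hypersurfaces and passages of Lemma 1 lie in a compact set $O'\subset O$.

Cover $\Lambda\setminus O$ by finitely many short flow boxes over transversal discs that miss $O'$. By subdividing the discs and sliding them along the flow, make them pairwise disjoint. Let $\Sigma$ be the union of these discs and all the $\Sigma^{\rm in}$ and $\Sigma^{\rm out}$. We identify the sections for different $s$ by their coordinates. Successive crossings of $\Sigma$ are separated by a time at least $t_*>0$.

Choose a smooth function $p:\Sigma\to[0,1]$ that vanishes near $\partial\Sigma$. We require that the flow boxes over $\operatorname{int}\{p=1\}$ still cover $\Lambda\setminus O$, and that $p=1$ near $\Lambda\cap\Sigma^{\rm in}\cap\{x=0\}$ and near $\Sigma^{\rm out}\cap W^u_{\rm loc}$. Follow an orbit and, independently at each crossing $q$, *stop* with probability $p(q)$. A *step* is the orbit segment up to the next stop.

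**Adapted norms.** For $q\in\Lambda\cap\Sigma$, identify $T_q\Sigma$ with the tangent space modulo $X_0(q)$. It splits into $N^u=E^{cu}/\mathbb RX_0$ and $N^s\cong E^s$. On these spaces define
$$|e|_u^2=\int_0^\infty e^{ct}\,|D\phi_0^{-t}e\wedge X_0(\phi_0^{-t}q)|^2\,dt,\qquad |e|_s^2=C_0\int_0^\infty e^{ct}\,|D\phi_0^te|^2\,dt.$$
By (H1) these are continuous Euclidean norms. At points of $\Lambda$, a Poincaré map of flight time $t$ contracts $N^s$, and its inverse contracts $N^u$, by a factor at most $e^{-ct/2}$. Take $C_0$ so large that
$$\|dz|N^s\|<\tfrac13\|dz|N^u\|\quad\text{on }\Sigma^{\rm out}\cap W^u_{\rm loc}. \tag{7}$$
This is possible because $N^u=\{dy=0\}$ there.

**Transitions.** Near any $q\in\Lambda\cap\operatorname{supp}p$, the next step is described by finitely many maps, which we call transitions.

- If $q\in\Sigma^{\rm in}\cap\{x=0\}$, the only transition is the passage of Lemma 1, and it has probability $P=1$. We take the neighbourhood of $q$ so thin that (7) holds at the points of $\Lambda$ near its image. Points with $x=0$ have no next step, and the chain dies there.
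- Otherwise, the forward orbit of $q$ reaches $\operatorname{int}\{p=1\}$. The transitions are the Poincaré maps to the crossings of $\operatorname{int}\Sigma$ up to that time. They and their probabilities $P$ are smooth in the point and in $s$. For them we put $\delta\equiv1$.

Fix a finite cover of $\Lambda\cap\operatorname{supp}p$ by relatively compact subsets of such neighbourhoods.

**Charts.** Let $D_\ell=\{|u|,|v|<\ell\}\subset\mathbb R^{d_u}\times\mathbb R^{d_s}$. For small $\ell$, cover $\Lambda\cap\operatorname{supp}p$ by finitely many charts $D_\ell$ centred on it. Each is an affine modification of a chart from a fixed atlas, and identifies $N^u$ and $N^s$ at its centre isometrically with the two factors. Assign to each chart a member of the preceding cover that contains it.

Choose smooth functions $\pi_i,\hat\pi_i$ with values in $[0,1]$ and compact support in chart $i$. We require $\hat\pi_i=1$ near $\operatorname{supp}\pi_i$, and $\sum\pi_i\le1$ with equality near $\Lambda\cap\operatorname{supp}p$.

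A state of our chain is a pair $(i,q)$. A *branch* $a$ consists of a source chart $i$, a transition $q\mapsto q'$, and a target chart $i'$. It is taken with probability
$$p_a=\hat\pi_i(q)\,P(q,s)\,\pi_{i'}(q').$$
With the remaining probability the chain dies. Write $\tau_a$ for the duration of the step.

**Lemma 2.** *Take $\ell$, and then $S$, small enough. Each branch that can occur can be written in the cross form*
$$q=(A(u,v,s),\,v),\qquad q'=(u,\,B(u,v,s)),$$
*where actual steps correspond to $\delta>0$. Regard $p_a$, $\delta$ and $\tau_a$ as functions of $(u,v,s)$, and put $G_a=(A,B)$, $j_a=|\det A_u|$ and $K_a=\operatorname{supp}p_a\cap\{\delta>0\}$. Then the following hold.*

**(B1)** *$G_a$ extends to a map $\mathbb R^{d_u+d_s}\times S\to D_{5\ell}$ with finite $C^{1+\eta}$ norm. It satisfies $\|A_u\|,\|B_v\|\le\theta_0$ and $\|A_v\|,\|B_u\|\le\epsilon_0$, where $\theta_0+\epsilon_0<1$.*

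**(B2)** *All these functions are smooth near $K_a$, and $|D^k(G_a,\delta,p_a)|\le C\delta^{1-k}$ on $K_a$ for $k\ge1$. The bounds (4) hold for $j_a$, and Lemma 1(iii) holds for the step. Where $\delta\le0$ we have $j_a=0$.*

**(B3)** *For complex $\zeta$ in a small disc about $0$, the functions*
$$p_aj_a\,e^{-\zeta\tau_a}\qquad\text{and}\qquad p_aj_a\int_0^{\tau_a}e^{-\zeta t}J(\phi^t_sq,s)\,dt,$$
*extended by zero outside $K_a$, are bounded and holomorphic in $\zeta$ with values in $C^\eta$.*

**(B4)** *On any 1-Lipschitz graph $v=g(u)$ in the target chart, the endpoints $q'$ of steps with $\delta\le t$ occupy a set of $u$ of measure at most $Ct$.*

*Proof.* The graph of a transition is a $C^{1+\eta}$ submanifold of $\Sigma\times\Sigma$, jointly in $s$. For a passage we use the extension to $\delta\le0$.

Take $s=0$ and a point $(q,q')\in\Lambda\times\Lambda$ of this graph with $\delta\ge0$. Its tangent space is
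$$\{(\mathsf a e^u+e^s,\ e^u+\mathsf b e^s):e^u\in N^u_{q'},\ e^s\in N^s_q\},$$
where $\mathsf a:N^u_{q'}\to N^u_q$ and $\mathsf b:N^s_q\to N^s_{q'}$ have norm at most $e^{-ct_*/2}$. For $\delta>0$ this is the property of the adapted norms. For $\delta=0$ it holds with $\mathsf a=\mathsf b=0$ by (3), because $N^s_q=\{dx=0\}$ and $N^u_{q'}=\{dy=0\}$.

Discard every branch for which the part $\delta\ge0$ of the graph at $s=0$ misses $\overline D_\ell\times\overline D_\ell$. Such a branch cannot occur for small $s$. By compactness, as $\ell\to0$ each remaining pair of charts is uniformly close to a point $(q,q')$ as above.

The inverse function theorem now gives the cross form on $D_{3\ell}$, with derivative as close as we wish to $\operatorname{diag}(\mathsf a,\mathsf b)$. Its values lie in $D_{5\ell}$. To extend it, precompose in each of $u$ and $v$ with a smooth 1-Lipschitz map into the ball of radius $3\ell$ that is the identity on the ball of radius $2\ell$. This proves (B1).

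For Poincaré maps the other claims are immediate, so consider a passage. By (3), the change of variables $(\delta,x_{\rm out},y_{\rm in},s)\mapsto(u,v,s)$ satisfies $|D^k|\le C\delta^{1-k}$ for $k\ge1$, and its derivative has bounded inverse. By the chain rule, its inverse satisfies the same bounds. Its Jacobian and the reciprocal of its Jacobian satisfy $|D^k|\le C\delta^{-k}$. Since $j_a$ and $j$ differ by this Jacobian, (B2) follows from Lemma 1.

Recall that $\kappa-1-2\epsilon>3\eta$ and $\tau_a\le C(1+|\log\delta|)$. Hence, for small $\zeta$, each function $f$ in (B3) satisfies $|f|\le C\delta^{2\eta}$ and $|Df|\le C\delta^{2\eta-1}$. As $\delta$ is Lipschitz, $f$ is bounded in $C^\eta$. Cauchy's formula then gives holomorphy in that norm.

Finally, by (7), the function $z(u,g(u))$ has derivative bounded below in a fixed direction of $u$. Since $\delta=z(q')/z_{\rm in}$, Fubini's theorem gives (B4). ∎

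Because $\Lambda$ is attracting, it has a neighbourhood $V_0$ such that, for small $s$, orbits from $V_0$ meet $\operatorname{supp}p$ only where $\sum\pi_i=1$. Call a smooth density in chart $i$ *admissible* if it is supported in $V_0\cap\{\hat\pi_i=1\}$. A chain started from an admissible probability density almost surely never dies, since the stable manifolds of equilibria have measure zero.

Choose $V$ to be a small flow box around $x_*$ over one of these sets. Flow-box coordinates express $F_T$ as an integral, over $t_0$ in a bounded interval, of the functions
$$F(s)=\int\rho_0(q,s)\int_0^\infty\chi_T(t-t_0)\,J(\phi_s^tq,s)\,dt\,dq. \tag{8}$$
The densities $\rho_0$ depend on $t_0$, are admissible, and are uniformly smooth in $(q,s)$. For large $T$ the inner integrand is supported in $(0,T)$. It is enough to estimate (8) uniformly in $t_0$.

## 4. Densities on unstable graphs

Put $\theta=\theta_0/(1-\epsilon_0)<1$. Write $\|h\|_\eta=\|h\|_\infty+[h]_\eta$, with the Hölder seminorm taken over distances at most $1$. Let $\mathcal G$ be the set of maps $g:\mathbb R^{d_u}\to\mathbb R^{d_s}$ with $\|Dg\|\le1$ and $[Dg]_\eta\le C_1$, each attached to a chart. For two graphs in the same chart, put $d(g,\tilde g)=\sup_{|u|\le5\ell}|g-\tilde g|$.

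For a branch $a$ leaving the chart of $g$, the equations
$$\alpha(u)=A(u,g(\alpha(u)),s),\qquad g_a(u)=B(u,g(\alpha(u)),s)$$
define a map $\alpha$ and an image graph $g_a$. Writing $Z=Dg(\alpha(u))$, we have
$$D\alpha=(I-A_vZ)^{-1}A_u,\qquad Dg_a=B_u+B_vZ(I-A_vZ)^{-1}A_u. \tag{9}$$
Thus $\|D\alpha\|\le\theta$ and $\|Dg_a\|\le1$. The last expression in (9) is $\theta^2$-Lipschitz in $Z$. So $[Dg_a]_\eta\le C+\theta^2C_1$, and $\mathcal G$ is invariant for large $C_1$. The defining equations also give $d(g_a,\tilde g_a)\le\theta\,d(g,\tilde g)$.

The branch carries a density $h$ on $g$ to the following density on $g_a$:
$$L_{a,g}h=W_{a,g}\cdot h\circ\alpha,\qquad W_{a,g}=p_a|\det D\alpha|=\frac{p_aj_a}{\det(I-A_vZ)}.$$
By (B3), $W_{a,g}$ is uniformly bounded in $C^\eta$. It is supported in $|u|\le\ell$. Let $\overline W_{a,g}\ge W_{a,g}$ be the same expression with $p_a$ replaced by the indicator of $K_a$. For $h\ge0$, changing variables gives
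$$\sum_a\int L_{a,g}h\le\int h,\qquad \int\overline W_{a,g}\,h\circ\alpha\le\int h. \tag{10}$$
By (4) and (B4),
$$\int_{\{\delta\le t\}}\overline W_{a,g}\le Ct^{\kappa-\epsilon}. \tag{11}$$

For a composable word $\mathbf a=a_1\cdots a_n$, define $g_{\mathbf a}$ and $L_{\mathbf a,g}h=W_{\mathbf a,g}\cdot h\circ\alpha_{\mathbf a}$ by iteration.

**Lemma 3.** *Uniformly in $n$, $g$ and $s$, we have $\sum_{|\mathbf a|=n}\|W_{\mathbf a,g}\|_\eta\le C$.*

*Proof.* Let $H_n$ be the supremum of this sum over $g$ and $s$. Define $\sigma_n$ in the same way with the supremum norm, and put $\sigma_0=1$. Then $\sigma_n$ is submultiplicative, and the product rule gives
$$H_n\le C\sum_{k=1}^n\sigma_{k-1}\sigma_{n-k}.$$
For $\beta=\eta/(\eta+d_u)$ we have the elementary inequality
$$\|h\|_\infty\le C\|h\|_\eta^{1-\beta}\|h\|_{L^1}^{\beta}. \tag{12}$$
By (10), $\sum_{\mathbf a}\|W_{\mathbf a,g}\|_{L^1}\le C$. So Hölder's inequality gives $\sigma_n\le CH_n^{1-\beta}$. The growth rate $\sigma=\lim\sigma_n^{1/n}$ therefore satisfies $\sigma\le\sigma^{1-\beta}$, which means $\sigma\le1$.

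Choose $n_0$ with $\sigma_{n_0}\theta^{n_0\eta}\le1/4$. Using (12) again,
$$\sum_{|\mathbf a|=n_0}\|L_{\mathbf a,g}h\|_\eta\le\tfrac14[h]_\eta+H_{n_0}\|h\|_\infty\le\tfrac12\|h\|_\eta+C\|h\|_{L^1}.$$
Iterating this inequality, with (10) controlling the $L^1$ terms, proves the lemma. ∎

## 5. The shadowing estimate

**Proposition 4.** *For large $T$, $\|F_T\|_{C^{r'}(S)}\le CT^{C}$.*

*Proof.* Consider (8) and put $n=\lceil T/t_*\rceil$. The first $n$ steps cover the time interval $[0,T]$.

**Continuing orbits in $s$.** Fix a word $\mathbf a$ of length $n$ and boundary data $(u_n,v_0)$. By (B1), the system
$$(u_{i-1},v_i)=G_{a_i}(u_i,v_{i-1},s),\qquad 1\le i\le n, \tag{13}$$
is a fixed-point equation for a contraction in the maximum norm, with constant $\theta_0+\epsilon_0$. Write its solution as $\omega_i=(u_i,v_{i-1})$.

Apply Section 4 to the horizontal graphs $g\equiv v_0$. This gives the exact formula
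$$F(s)=\sum_{|\mathbf a|=n}\iint\Phi\,\prod_{i=1}^nW_i\;du_n\,dv_0. \tag{14}$$
Here $W_i$ is the weight of step $i$, and $\Phi$ is the integrand of the outer integral in (8), evaluated at $q=(u_0,v_0)$.

From now on we differentiate in $s$ with $(u_n,v_0)$ fixed. Then $\partial_s\omega_i$ is a finite-time shadowing direction. The derivatives of the $W_i$ record the change in the probability of the shadowing orbit.

**Sorting orbits by their closest passage.** Let $\varphi:\mathbb R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Let $\delta_i$ be the value of $\delta$ at step $i$. Put
$$\Theta_m=\prod_{i=1}^n\varphi(2^m\delta_i),\qquad \Theta_{-1}=0.$$
Let $F^{(m)}$ be (14) with the factor $\Theta_m-\Theta_{m-1}$ inserted. Then $F=\sum_{m\ge0}F^{(m)}$ pointwise.

Fix $m$ and put $R=2^m$. The integrand of $F^{(m)}$ is smooth and compactly supported. On its support,
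$$\frac1{2R}\le\min_i\delta_i\le\frac2R.$$

**Pointwise derivatives.** Write $\partial^k$ for any derivative of order $k$ in $s$. We claim that on this support
$$\max_i|\partial^k\omega_i|\le CR^{k-1}\qquad(k\ge1). \tag{15}$$
To see this, differentiate (13) $k$ times and argue by induction. The terms containing $\partial^k\omega$ are absorbed by the contraction. Every other term is a derivative $D^lG$ applied to $l$ derivatives of $(\omega_i,s)$ whose orders sum to $k$. By (B2), such a term is $O(R^{l-1}R^{k-l})$. This proves (15), with constants independent of $n$.

The same count gives a chain rule. If $|D^lf|\le C'R^l$ at $(\omega_i,s)$ for all $l\le k$, then $|\partial^k[f(\omega_i,s)]|\le CC'R^k$. This applies to $DG_{a_i}$, to $p_{a_i}$ and to $\varphi(R\delta_i)$ with bounded $C'$. It applies to $j_{a_i}$ with $C'=CR^\epsilon j_{a_i}$.

The slopes $Z_i$ of the successive graphs obey the contracting recursion (9), with $Z_0=0$. Induction on $k$ and summation of a geometric series give $|\partial^kZ_i|\le CR^k$. Hence
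$$|\partial^kW_i|\le CR^{k+\epsilon}\,\overline W_i,\qquad |\partial^k(\Theta_m-\Theta_{m-1})|\le Cn^kR^k.$$

To bound $\Phi$, split its time integral into the $n$ steps and parametrize each step as in Lemma 1(iii). The elapsed time is a sum of at most $n$ terms, each with $k$-th derivative $O((m+1)R^k)$. Therefore
$$|\partial^k\Phi|\le C\,(n(m+1))^{k+1}R^k.$$

At most $k$ weights are differentiated in any term of Leibniz's rule. It follows that
$$|\partial^kF^{(m)}|\le Cn^CR^{k+(k+1)\epsilon}\max_{|E|\le k,\ 1\le l\le n}\ \sum_{\mathbf a}\iint\mathbf 1_{\{\delta_l\le2/R\}}\prod_{i\in E}\overline W_i\prod_{i\notin E}W_i\;du_n\,dv_0, \tag{16}$$
where $E\subset\{1,\dots,n\}$ and $|v_0|\le\ell$.

**The probability of a close passage.** We bound the sum in (16) in three stages.

1. Sum and integrate out steps $n,n-1,\dots,l+1$ using (10). A step outside $E$ costs a factor at most $1$. A step in $E$ costs at most the number of branches.
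2. Bound the product of the weights before step $l$ by its supremum, and integrate step $l$ using (11). This gives a factor $CR^{-\kappa+\epsilon}$.
3. Sum the suprema over $a_1,\dots,a_{l-1}$. The set $E$ cuts these steps into at most $k+1$ blocks. Each block contributes a bounded factor by Lemma 3, and each step in $E$ contributes a bounded factor.

We conclude that
$$\|F^{(m)}\|_{C^k}\le Cn^CR^{k-\kappa+(k_0+2)\epsilon},\qquad 0\le k\le k_0.$$
By (2), the same bound holds with $r'$ in place of $k$. By (1), it is summable over $m$. ∎

## 6. Convergence that is uniform in the parameter

**Proposition 5.** *There is a function $m_J$ on $S$ such that, for every admissible density $\rho_0$ and every $N$, the function (8) satisfies*
$$F(s)=m_J(s)\int\rho_0\,dq+O(T^{-N}).$$
*The estimate is uniform for $s\in S$, bounded $t_0$ and $C^1$-bounded $\rho_0$.*

### A Banach space

Consider Borel functions $\psi$ on the disjoint union of the charts, compactly supported in $D_{5\ell}$, whose $L^1$ norms on graphs $g\in\mathcal G$ are uniformly bounded. For $h\in C^\eta(\mathbb R^{d_u})$ put
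$$\psi[g,h]=\int\psi(u,g(u))\,h(u)\,du.$$
Let $|\psi|_w$, $\|\psi\|_1$ and $\|\psi\|_2$ be the least constants such that, for all $g,\tilde g$ and all $h\in C^\eta$,
$$|\psi[g,h]|\le|\psi|_w\|h\|_\eta,\qquad |\psi[g,h]|\le\|\psi\|_1\|h\|_{\eta/2},$$
$$|\psi[g,h]-\psi[\tilde g,h]|\le\|\psi\|_2\,d(g,\tilde g)^{\eta/4}\|h\|_\eta.$$
Let $\mathcal B$ be the completion of the functions with $\|\psi\|=\|\psi\|_1+\|\psi\|_2<\infty$. Its elements are functionals of $(g,h)$, so $|\cdot|_w$ is a norm on it. Integrating over horizontal graphs shows that pairing with a $C^1$ density, written $(\psi,\rho_0)$, is bounded on $\mathcal B$.

We need two further properties.

- *The unit ball of $\mathcal B$ is totally bounded in $|\cdot|_w$.* Only graphs meeting $D_{5\ell}$ matter, and only $h$ supported in a fixed ball. Such pairs $(g,h)$ with $\|h\|_\eta\le1$ are totally bounded for $d$ and $\|\cdot\|_{\eta/2}$. The Arzelà–Ascoli theorem applies.
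- *Smooth functions are dense in $|\cdot|_w$.* The class $\mathcal G$ is translation invariant, so translating $\psi$ by a small vector $e$ changes it by at most $C|e|^{\eta/4}\|\psi\|$ in $|\cdot|_w$. Hence mollifications converge.

Define
$$Q_{s,\zeta}\psi(i,q)=\sum_ap_a\,e^{-\zeta\tau_a}\psi(i',q'),\qquad I_{s,\zeta}J(i,q)=\sum_ap_a\int_0^{\tau_a}e^{-\zeta t}J(\phi_s^tq,s)\,dt,$$
and write $Q_s=Q_{s,0}$. By Section 4,
$$(Q_s^n\psi)[g,h]=\sum_{|\mathbf a|=n}\psi[g_{\mathbf a},L_{\mathbf a,g}h].$$

**Lemma 6.** *There is $\theta_1<1$ such that*
$$|Q_s^n\psi|_w\le C|\psi|_w,\qquad \|Q_s^n\psi\|\le C\theta_1^n\|\psi\|+C|\psi|_w,\qquad |(Q_s-Q_0)\psi|_w\le C|s|^{\eta/4}\|\psi\|.$$
*For $\zeta$ in a small disc, the operators $Q_{s,\zeta}$ and the elements $I_{s,\zeta}J\in\mathcal B$ are holomorphic in $\zeta$ and bounded uniformly in $s$.*

*Proof.* The first bound follows from Lemma 3.

Suppose $\|h\|_{\eta/2}\le1$, and let $h_1$ be its mollification at scale $\theta^n$. Since $\alpha_{\mathbf a}$ is $\theta^n$-Lipschitz,
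$$\|h_1\circ\alpha_{\mathbf a}\|_\eta\le C,\qquad \|(h-h_1)\circ\alpha_{\mathbf a}\|_{\eta/2}\le C\theta^{n\eta/2}.$$
Lemma 3 gives
$$\|Q_s^n\psi\|_1\le C\theta^{n\eta/2}\|\psi\|_1+C|\psi|_w. \tag{17}$$

Next let $d=d(g,\tilde g)\le1$. By (2), $|Dg-D\tilde g|\le Cd^{\eta/2}$ on $|u|\le5\ell$. Therefore $\|L_{\mathbf a,g}h-L_{\mathbf a,\tilde g}h\|_\infty\le C_nd^{\eta/2}\|h\|_\eta$. Interpolating with the $C^\eta$ bound gives
$$\|L_{\mathbf a,g}h-L_{\mathbf a,\tilde g}h\|_{\eta/2}\le C_nd^{\eta/4}\|h\|_\eta,$$
which also holds trivially for $d>1$. Since $d(g_{\mathbf a},\tilde g_{\mathbf a})\le\theta^nd$, Lemma 3 yields
$$\|Q_s^n\psi\|_2\le C\theta^{n\eta/4}\|\psi\|_2+C_n\|\psi\|_1.$$
Fix $n$ so that the first coefficient is at most $1/2$, and iterate using (17). This proves the second bound.

Changing the parameter from $0$ to $s$ moves $g_a$ by $O(|s|)$. It changes $L_{a,g}h$ by $O(|s|^\eta\|h\|_\eta)$ in the supremum norm. The same interpolation gives the third bound.

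Finally, these estimates for a single step are linear in the $C^\eta$ norms of the weights $p_aj_a$. So the last assertion follows from (B3). For $I_{s,\zeta}J$, apply the operator with the second weight in (B3) to a smooth cutoff equal to $1$ on $D_\ell$. ∎

We use two standard consequences of Lemma 6 and the total boundedness of the unit ball.

- By Hennion's theorem [H], $Q_s$ has essential spectral radius at most $\theta_1$. Since $Q_s$ is power bounded, its Cesàro means converge to its spectral projection $\Pi_s$ at $1$.
- By the Keller–Liverani theorem [KL], for a small circle around an eigenvalue of $Q_0$ of modulus greater than $\theta_1$, and for small $s$, the resolvents of $Q_s$ are uniformly bounded on the circle and the enclosed spectral projection has constant rank.

Let $\bar\tau_s=I_{s,0}1$ be the expected duration of a step. Fix an admissible probability density $\rho_*$. Then
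$$t_*\le(Q_s^n\bar\tau_s,\rho_*)\le C\quad\text{for all }n,\qquad\text{so}\qquad (\Pi_s\bar\tau_s,\rho_*)\ge t_*. \tag{18}$$
In particular, $1$ is an eigenvalue of every $Q_s$.

**Lemma 7.** *$\Pi_0$ has rank one.*

*Proof.* Thicken functions $f\in C_c(\operatorname{int}\Sigma)$ along short flow boxes and apply (H3). For almost every $q$ in the charts, the sum of $f$ over the crossings up to time $t$, divided by $t$, tends to a number $\nu(f)$ independent of $q$.

Make the random choices of stops and charts at all crossings, whether or not the chain has died. These choices are independent, so by the strong law the stops occur at rate $\nu(p)$. This rate is positive. Indeed, by (18) and Fatou's lemma, the time $t_n$ of the $n$-th stop satisfies $\liminf t_n/n<\infty$ almost surely when the chain starts from $\rho_*$.

Let $\psi$ be smooth. By the strong law again, on the event that the chain never dies, the averages of $\psi$ along it tend to
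$$c(\psi)=\nu\Big(p\sum_i\pi_i\,\psi(i,\cdot)\Big)\Big/\nu(p).$$
If $c(\psi)=0$, the Cesàro means of $Q_0^n\psi$ therefore tend to zero boundedly and almost everywhere. It follows that $e\mapsto(\Pi_0\psi)[g+e,h]$ vanishes as a distribution in $e\in\mathbb R^{d_s}$. This function is continuous, so $\Pi_0\psi=0$.

Thus $\Pi_0$ has rank at most one on smooth functions. It is continuous in $|\cdot|_w$, and smooth functions are dense in that norm. So its rank is at most one, and (18) shows that it is exactly one. ∎

### Proof of Proposition 5

Apply [KL], and then analytic perturbation theory in $\zeta$. There are $r_1,\zeta_0>0$ such that, for $s\in S$ and $|\zeta|\le\zeta_0$:

- the spectrum of $Q_{s,\zeta}$ in $|\lambda-1|\le r_1$ is a single simple eigenvalue $\lambda_s(\zeta)$, with $\lambda_s(0)=1$ and projection $\Pi_{s,\zeta}$;
- the resolvent is uniformly bounded on $|\lambda-1|=r_1$;
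- the spectral radius is less than $1+r_1/2$, by the uniform power boundedness of $Q_s$.

Put $f(t)=\int\rho_0(q)J(\phi_s^tq,s)\,dq$. Splitting the orbit into steps shows that, for $\operatorname{Re}\zeta>0$, the Laplace transform $\hat f(\zeta)$ is the value at $\lambda=1$ of
$$\sum_{n\ge0}\lambda^{-n-1}\,(Q_{s,\zeta}^nI_{s,\zeta}J,\rho_0). \tag{19}$$
This series is holomorphic for $|\lambda|>e^{-t_*\operatorname{Re}\zeta}$. It agrees with $((\lambda-Q_{s,\zeta})^{-1}I_{s,\zeta}J,\rho_0)$ for large $\lambda$, and hence near $\lambda=1$ by continuation. The residue of the latter function at $\lambda_s(\zeta)$ is
$$a_J(\zeta)=(\Pi_{s,\zeta}I_{s,\zeta}J,\rho_0).$$

First take $J=1$ and $\rho_0=\rho_*$. By (18), $|a_1(\zeta)|\ge t_*/2$ after decreasing $\zeta_0$. Since (19) has no pole at $1$, we get $\lambda_s(\zeta)\ne1$ for $\operatorname{Re}\zeta>0$. So for general $J$ and $\rho_0$,
$$\hat f(\zeta)=\frac{a_J(\zeta)}{1-\lambda_s(\zeta)}+b_J(\zeta),$$
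where $a_J$ and $b_J$ are holomorphic and uniformly bounded for $|\zeta|<\zeta_0$.

For $J=1$ and $\rho_0=\rho_*$ the left side is $1/\zeta$. This gives
$$\frac{\zeta}{1-\lambda_s(\zeta)}=\frac{1-\zeta b_1(\zeta)}{a_1(\zeta)},$$
which is holomorphic and uniformly bounded. Therefore, in general, $\zeta\hat f(\zeta)$ extends to a uniformly bounded holomorphic function on the disc.

Because $\Pi_s$ has rank one, we can define $m_J(s)$ by $\Pi_sI_{s,0}J=m_J(s)\,\Pi_s\bar\tau_s$. Comparison with $J=1$ shows that the value of $\zeta\hat f(\zeta)$ at $0$ is $\bar f=m_J(s)\int\rho_0$.

Put $\tilde\chi(\zeta)=\int\chi(t)e^{\zeta t}\,dt$. By Fourier inversion,
$$F(s)-\bar f=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=1/T}\Big(\hat f(\zeta)-\frac{\bar f}\zeta\Big)e^{\zeta t_0}\,\tilde\chi(T\zeta)\,d\zeta.$$
Replace the part of the contour inside $|\zeta|=\zeta_0/2$ by the left arc of that circle. On the new contour the expression in parentheses is $O(T)$, because $f$ is bounded. Also $\operatorname{Re}(T\zeta)\le1$ there, so $|\tilde\chi(T\zeta)|\le C|T\zeta|^{-N-1}$. The integral is therefore $O(T^{-N})$. ∎

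## 7. Proof of Theorem A

Condition (H1) is open. By [A, Theorem A], almost every point in the trapping region of a sectional-hyperbolic attracting set of a $C^2$ field lies in the basin of one of finitely many physical measures. So for $s\in S$, the time average $\bar J_s$ exists almost everywhere in $U$.

By Proposition 5 and dominated convergence, $\int\bar J_s\rho_0=m_J(s)\int\rho_0$ for every admissible $\rho_0$. Hence $\bar J_s=m_J(s)$ almost everywhere in $\Sigma$ near $\Lambda\cap\operatorname{supp}p$. For small $s$, every orbit in $U$ that does not converge to an equilibrium crosses this neighbourhood. Taking a countable dense set of observables proves (a), with $\langle J\rangle=m_J$.

Integrating Proposition 5 over $t_0$ gives $\|F_T-\langle J\rangle\|_{C^0}=O(T^{-N})$ for every $N$. By Proposition 4 and (2),
$$\|F_{2T}-F_T\|_{C^r}\le C\,T^{-N(1-r/r')}\,T^{Cr/r'},$$
where the exponent in the last factor does not depend on $N$. Summing over $T,2T,4T,\dots$ proves (b) and (c). ∎

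## 8. Proof of Theorem C

We construct a family in which the support of the physical measure jumps at $s=0$.

**The family.** Let $f_0$ be an odd map of $[-16,16]\setminus\{0\}$. On $(0,16]$ take it smooth, with $f_0'\ge1.1$, with $f_0(x)=-15+x^{1/\kappa}$ near $0$, and with these values:

| $x$ | $0^+$ | 3 | 5 | 10 | 11 | 15 | 16 |
|---|---|---|---|---|---|---|---|
| $f_0(x)$ | −15 | −11 | −3 | 3 | 5 | 10 | 12 |

This is possible because all the secant slopes are at least $1.2$. Let $b$ be a smooth cutoff equal to $1$ near $0$ and to $0$ for $x\ge1$. Put $f_s=f_0-sb$ on $(0,16]$, and extend $f_s$ as an odd map.

Apply the geometric Lorenz construction [AP, §3.3]. Use a linear saddle with eigenvalues $1$, $-1/\kappa$ and a very negative third eigenvalue, and let the smooth reinjection realize $f_s$. This gives a smooth family $X_s$ whose return map is a skew product over $f_s$ with strongly contracted fibres. Its return time satisfies $\tau(x)\le C(1+|\log|x||)$. Conditions (H1) and (H2) hold with the given $\kappa$. The customary assumption $f'>\sqrt2$ is needed only for transitivity.

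**Invariant densities.** The two inverse branches of $f_s$, extended by $0$ beyond the cusp values, are $C^{1+\eta}$ contractions. So the proof of Lemma 3 applies to $f_s$, with no stable variable and with a cutoff equal to $1$ on the forward-invariant interval $[-15.5,15.5]$. The iterates of a smooth density on this interval are therefore bounded in $C^\eta$, uniformly in $s$. Limits of their Cesàro means give invariant probability densities $h_s$, also bounded in $C^\eta$.

If $h$ is a continuous signed invariant density for $f_0$, then $|h|$ is invariant too. If moreover $h(0)=0$, then $h$ vanishes at all preimages of $0$. These are dense by expansion, so $h=0$. Consequently $h_0$ is the only continuous invariant probability density, and $h_0(0)>0$.

By approximation, the Cesàro means of every $L^1$ probability density converge to $h_0$. So $h_0\,dx$ is ergodic and its basin has full measure. Since the fibres contract and $\tau$ is integrable, (H3) follows. By compactness, $h_s\to h_0$ uniformly as $s\to0$. Hence $h_s\ge c>0$ near $x=0$ for small $s$.

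**The jump.** For small $s\le0$, the table shows that
$$K=[-3,3]\cup\pm[5,10]\cup\pm[11,15]$$
is forward invariant.

For small $s>0$, the third iterate of $f_s$ maps $(0,s^\kappa)$ slightly to the left of $-3$. This point lies on the repelling periodic orbit $-3\mapsto11\mapsto5\mapsto-3$. So there is a fixed compact interval $I\subset(-5,-3)$ that every orbit from $(0,s^\kappa)$ visits before returning to $(0,s^\kappa)$. By the ergodic theorem,
$$\int_Ih_s\ge\int_0^{s^\kappa}h_s\ge cs^\kappa.$$

Take a smooth $J\ge0$ supported in a thin flow box over the strip $-5<x<-3$ of the section, and positive over $I$. For $s\le0$, orbits starting over $K$ never meet its support. By Theorem A(a), $\langle J\rangle(s)=0$. For $s>0$, Theorem A(a) and the ergodic theorem give
$$\langle J\rangle(s)\ge c\,\frac{\int_Ih_s}{\int\tau h_s}\ge c's^\kappa.$$
A $C^r$ function that vanishes for $s\le0$ is $O(s^r)$. So $\langle J\rangle$ is not $C^r$ near $0$ for any $r>\kappa$. ∎
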